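\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hecke}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\OO}{{\rm O}}
\newcommand{\cusp}{{\rm cusp}}

\begin{document}

\title{On the theta correspondence as a functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 22E50; Secondary 11F27}

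\begin{abstract}
For a symplectic-orthogonal or unitary dual pair over a $p$-adic field in the stable range, we prove that the big theta lift is an exact and fully faithful functor on all smooth representations of the smaller group, and that it preserves every $\Ext$ group. For an arbitrary such pair, we determine the Bernstein blocks on which this holds, and those on which the Weil representation is projective. For these pairs, this settles a question of D.~Prasad.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field of characteristic zero, and $(G,H)$ a symplectic-orthogonal or unitary dual pair over $F$, attached to spaces $W$ and $V$. Let $\omega$ be its Weil representation. The Howe duality theorem of Waldspurger \cite{Wa} and Gan--Takeda \cite{GT} says that for an irreducible representation $\pi$ of $G$, the representation $\Theta(\pi)=(\omega\otimes\pi)_G$ of $H$ has at most one irreducible quotient, and that this quotient determines $\pi$.

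The definition of $\Theta$ makes sense for every smooth representation of $G$, but Howe duality is silent about the resulting functor. At the end of the introduction to \cite{Pr}, Prasad proposed to study this functor. He suggested three things when $G$ is no larger than $H$: that the fixed vectors $\omega^{K\times K'}$ of compact open subgroups are finitely generated over the Hecke algebras of both groups, that they are projective over the Hecke algebra of $G$, and that they give an embedding of the category of representations of $G$ into that of $H$.

The derived functors of $\Theta$ were introduced by Adams, Prasad and Savin \cite{APS}. Projectivity in the stable range is, as far as we know, due to Loke and Przebinda \cite{LP}. For pairs of general linear groups, Chen, Li, Long, Tang and Zou \cite{CLLTZ} found the exact range of projectivity, and Moss and Trias \cite{MT} proved finiteness results. For unitary representations there is the theorem of J.-S.~Li \cite{Li} in the stable range, made functorial for $C^*$-algebras by Goffeng, Mesland and \c{S}eng\"un \cite{GMS}. We know of no earlier result on the fullness of $\Theta$ on smooth representations in the stable range, or on its effect on $\Ext$ groups.

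In this paper we settle all three of Prasad's suggestions. Put $n=\dim W$, and let $r$ be the Witt index of $V$. Finite generation always holds. If $W$ is isotropic, $\omega$ is projective over $G$ exactly when $r\geq n-1$, so the second suggestion fails in general. The functor $\Theta$ is faithful exactly when $r\geq n$, and then much more than an embedding is true:
$$\Ext^i_G[M,M']\;\cong\;\Ext^i_H[\Theta(M),\Theta(M')]$$
for all $i\geq0$ and all smooth representations $M,M'$ of $G$. These statements follow from sharp criteria for a single Bernstein block, which apply to pairs of any size (Theorems \ref{block} and \ref{global}). Quaternionic pairs are not treated.

One tool comes from the paper of Nori and Prasad \cite{NP} on Schneider--Stuhler duality. A Bernstein block is the category of modules over an algebra finite over a noetherian center. By completing at the maximal ideals of the center, one can test a homological statement about arbitrary modules on the simple ones. We use this principle inside an induction on $n$ to prove projectivity, and a similar test on simple modules to prove that the map on $\Hom$ spaces induced by $\Theta$ is bijective. The induction is driven by Kudla's filtrations of the Jacquet modules of $\omega$, one for $G$ and one for $H$. Playing two filtrations against each other is modeled on the work of Chan and Savin \cite{CS} on branching laws. The main new ingredient is that all $\Ext$ groups vanish from a lift of a smaller group in the Witt tower to a lift of a larger one. This removes the boundary terms in both filtrations.

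\section{The Weil representation and its Jacquet modules}

Let $E$ be $F$ or a quadratic extension of $F$, and let $\epsilon=\pm1$. Put $\epsilon_0=\epsilon$ if $E=F$, and $\epsilon_0=0$ otherwise. Fix a Witt tower of $(-\epsilon)$-Hermitian spaces over $E$ and a Witt tower of $\epsilon$-Hermitian spaces. We write $W_n$ for the member of the first tower of \emph{dimension} $n$, and $V_r$ for the member of the second of \emph{Witt index} $r$. Their isometry groups are $G_n$ and $H_r$. A symplectic group paired with an odd orthogonal group is replaced by its metaplectic cover, and only its genuine representations are considered.

Fix an additive character and unitary splitting characters $\chi_V,\chi_W$, constant along the towers, as in \cite{GT}. Let $\omega_{n,r}$ be the resulting Weil representation of $G_n\times H_r$. For a smooth representation $M$ of $G_n$, put
$$\Theta_{n,r}M=(\omega_{n,r}\otimes M)_{G_n},\qquad L_i\Theta_{n,r}M=\Tor_i^{G_n}[\omega_{n,r},M].$$
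These are taken to be zero if $r<0$. For $\pi$ irreducible, $\Theta_{n,r}\pi$ is the usual big theta lift of $\pi^\vee$. The functor $\Theta_{n,r}$ is right exact and commutes with direct sums.

The stabilizer of a $j$-dimensional isotropic subspace has Levi factor $\GL_j\times G_{n-2j}$ in $G_n$, and $\GL_j\times H_{r-j}$ in $H_r$, where $\GL_j=\GL_j(E)$. In a metaplectic group, $\GL_j$ means its preimage, and the splitting character is read as a genuine character of it. For either group, $I_j$ denotes normalized induction from this stabilizer, $J_j$ the normalized Jacquet functor, and $\bar J_j$ the Jacquet functor of the opposite subgroup. We write $\rho\rtimes M=I_j(\rho\otimes M)$. A representation of $G_n$ or $H_r$ is cuspidal if all $J_j$ kill it. In particular, the split group $\OO(1,1)$ has no cuspidal representations.

We use the following results of Bernstein \cite{center,lectures}. They hold for covering groups by \cite{FP}, and pass from special orthogonal to orthogonal groups by restriction and induction.
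\begin{itemize}
\item The functor $I_j$ preserves finite generation. It has left adjoint $J_j$ and right adjoint $\bar J_j$. Hence all three functors preserve projectives, the adjunctions hold for $\Ext$, and $\Tor_i[N,I_jA]=\Tor_i[J_jN,A]$.
\item The category of smooth representations is the product of its blocks, indexed by inertial classes of cuspidal data. Each block is the category of modules over an algebra of finite global dimension, finite over a finitely generated central $\C$-algebra.
\end{itemize}

Put
$$c=c(n,r)=\tfrac12(\dim V_r-n-\epsilon_0+1).$$
Then $c(n-2j,r-j)=c$, $c(n-2,r)=c+1$ and $c(n,r-1)=c-1$. A superscript ``cusp'' denotes the direct summand on which $\GL_j$ acts through its cuspidal blocks. For $j=1$ this is the whole module.

Kudla's filtration of the Jacquet module of $\omega_{n,r}$ for $G_n$ (\cite{Ku}; see \cite[Lemma 5.1]{GT}) gives an exact sequence of $\GL_j\times G_{n-2j}\times H_r$-modules
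\begin{equation}\label{kudla}
0\to I_j\big(\Sc(\GL_j)\otimes\omega_{n-2j,r-j}\big)^{\cusp}\to (J_j\omega_{n,r})^{\cusp}\to \chi_V|\cdot|_E^{c}\otimes\omega_{n-2,r}\to0 .
\end{equation}
The induction here is to $H_r$, and \emph{the last term is present only if $j=1$}. The remaining pieces of the filtration have no cuspidal part: on $\GL_j$ they are either induced from a proper parabolic subgroup, or given by a character with $j>1$. There is the same sequence with the two groups interchanged. Its last term is $\chi_W|\cdot|_E^{1-c}\otimes\omega_{n,r-1}$.

In both sequences, $\Sc(\GL_j)$ is the regular bimodule for the copies of $\GL_j$ in $G_n$ and $H_r$, twisted by $\chi_V$, $\chi_W$ and Galois conjugation. Tensoring with it is an equivalence, which sends a representation $\rho$ of the first copy to $\chi_W$ times the Galois conjugate of $\chi_V\rho$. We use it to identify the representations of the two copies. We write $\nu^x$ for the character $\chi_V^{-1}|\cdot|_E^x$ of $\GL_1\subset G_n$, and also for the corresponding character $\chi_W|\cdot|_E^x$ of $\GL_1\subset H_r$.

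\begin{lem}\label{les}
(a) Let $\rho$ be a smooth representation of $\GL_j$ in a cuspidal block, and $M$ a smooth representation of $G_{n-2j}$. There is a long exact sequence
$$\cdots\to T_{i+1}\to\rho\rtimes L_i\Theta_{n-2j,r-j}M\to L_i\Theta_{n,r}(\rho\rtimes M)\to T_i\to\cdots .$$
Here $T_i=0$ if $j>1$. If $j=1$, then
$$T_i=\bigoplus_{a+b=i}\Tor_a^{\GL_1}[\chi_V|\cdot|_E^c,\rho]\otimes L_b\Theta_{n-2,r}M .$$
For a character $\rho$, the first factor is $\C$ if $\rho=\nu^{-c}$ and $a\in\{0,1\}$, and is zero otherwise.

(b) Let $M$ be a smooth representation of $G_n$, and let $j\leq r$. There is a long exact sequence, natural in $M$,
$$\cdots\to L_i\Theta_{n-2j,r-j}(J_jM)^{\cusp}\to (J_jL_i\Theta_{n,r}M)^{\cusp}\to\nu^{1-c}\otimes L_i\Theta_{n,r-1}M\to\cdots .$$
The third term is present only if $j=1$. The first is zero if $W_n$ has Witt index less than $j$. The same holds with $\bar J_j$ in place of $J_j$ and $\nu^{c-1}$ in place of $\nu^{1-c}$.
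\end{lem}

\begin{proof}
For (a), use $\Tor_i[\omega_{n,r},\rho\rtimes M]=\Tor_i[J_j\omega_{n,r},\rho\otimes M]$ and \eqref{kudla}. For (b), tensor the sequence for $H_r$ with a projective resolution of $M$, and apply the same adjunction to its first term.

For the last assertion, conjugate by Weyl elements of $G_n$ and $H_r$ which exchange the isotropic subspaces with their duals. These centralize the smaller classical groups. They act on $\GL_j$ by conjugate inverse transpose and fix the splitting characters. So they respect our identification and send $\nu^x$ to $\nu^{-x}$.
\end{proof}

\section{The theorems of Kudla and Sun--Zhu}

For an irreducible representation $\pi$ of $G_n$, let $r(\pi)$ be the least $r$ with $\Theta_{n,r}\pi\neq0$. We recall two theorems. The first is in \cite{Ku} and \cite[Chapitre 3]{MVW}, and the second in \cite{SZ}.

\begin{thm}\label{known}
(a) Let $\sigma$ be an irreducible cuspidal representation of $G_{n_0}$. Then $\theta_r=\Theta_{n_0,r}\sigma$ is irreducible for every $r\geq r(\sigma)$. The representation $\theta_{r(\sigma)}$ is cuspidal, and it determines $n_0$ and $\sigma$.

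(b) (Conservation relation.) Let $r^-(\pi)$ be the first occurrence index for the companion tower. This is the other Witt tower with the same parity of dimension and the same $\chi_V$. If $G_n$ is orthogonal, it is the same tower with $\omega$ twisted by $\det$. Then $r(\pi)+r^-(\pi)=n$ for every irreducible representation $\pi$ of $G_n$.
\end{thm}

By Lemma \ref{les}(b), for $r>r(\sigma)$ we have
\begin{equation}\label{jtheta}
J_1\theta_r=\nu^{1-c(n_0,r)}\otimes\theta_{r-1}.
\end{equation}

Call the inertial class $\{\nu^x:x\in\C\}$ of $\GL_1$ \emph{critical}. A block of $G_n$ is given by three data:
\begin{itemize}
\item an irreducible cuspidal representation $\sigma$ of some $G_{n_0}$;
\item a multiset $\fa$ of non-critical cuspidal inertial classes of groups $\GL_j$, each taken up to conjugate duality;
\item the number $e$ of critical factors in the cuspidal support.
\end{itemize}
We denote this block by $\M(\sigma,\fa,e)$. If $|\fa|$ is the sum of the sizes $j$ in $\fa$, then $n=n_0+2|\fa|+2e$. Blocks of $H_r$ are labeled in the same way. Given $r$, put
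$$\ell=r-r(\sigma)-|\fa| .$$
We say that the block has \emph{type} $(e,\ell)$ with respect to $H_r$. The component of $\omega_{n,r}$ \emph{attached} to a block is its component in the contragredient block.

The following are the results of this paper.

\begin{thm}\label{block}
Let $\M$ be a block of $G_n$, of type $(e,\ell)$ with respect to $H_r$. Write $\Theta=\Theta_{n,r}$.
\begin{enumerate}
\item The functor $\Theta$ is zero on $\M$ if and only if $\ell<0$.
\item Suppose $\ell\geq0$. Then $\Theta$ is exact on $\M$ if and only if $\ell\geq2e-1$. Equivalently, this is the condition for the component of $\omega_{n,r}$ attached to $\M$ to be projective.
\item The functor $\Theta$ is faithful on $\M$ if and only if $\ell\geq2e$. In this case it induces isomorphisms
$$\Ext^i_{G_n}[M,M']\xrightarrow{\ \sim\ }\Ext^i_{H_r}[\Theta M,\Theta M']$$
for all $i\geq0$ and all $M,M'$ in $\M$.
\end{enumerate}
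\end{thm}

\begin{thm}\label{global}
Let $n$ and $r$ be arbitrary.
\begin{enumerate}
\item For compact open subgroups $K\subset G_n$ and $K'\subset H_r$, the space $\omega_{n,r}^{K\times K'}$ is finitely generated over each of the two Hecke algebras.
\item The representation $\omega_{n,r}$ is projective over $G_n$ if and only if $W_n$ is anisotropic or $r\geq n-1$.
\item The functor $\Theta_{n,r}$ is faithful if and only if $r\geq n$. In this case it is exact and fully faithful, and it induces isomorphisms on $\Ext^i$ for all $i$ and all smooth representations.
\item If $n'<n\leq r$, then $\Ext^i_{H_r}[\Theta_{n',r}M',\Theta_{n,r}M]=0$ for all $i\geq0$ and all smooth representations $M'$ of $G_{n'}$ and $M$ of $G_n$.
\end{enumerate}
\end{thm}

\begin{remark}
For the pair $(\Sp_{2k},\OO_{k+1,k+1})$ with $k\geq1$, the symplectic group is the smaller member, but $\omega$ is projective over it only for $k\leq2$. On the other hand, if a block has no critical factor, then $\Theta$ is either zero on it or an embedding preserving all $\Ext$ groups, whatever the sizes of the two groups.
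\end{remark}

The rest of this section sets up the induction and proves the first part of each theorem. Types change as follows.
\begin{center}
\begin{tabular}{l|l}
operation & new type\\ \hline
remove a non-critical factor $\GL_j$, replace $r$ by $r-j$ & $(e,\ell)$\\
remove a critical factor, replace $r$ by $r-1$ & $(e-1,\ell-1)$\\
remove a critical factor, keep $r$ & $(e-1,\ell)$\\
keep the block, replace $r$ by $r-1$ & $(e,\ell-1)$
\end{tabular}
\end{center}

For each cuspidal block of $\GL_j$, choose a finitely generated projective generator $\Sigma$. For the critical class take $\Sigma_0=\nu^0\otimes\C[t,t^{-1}]$, with $\GL_1$ acting on the second factor through the valuation.

Define \emph{basic} projectives inductively. They are the irreducible cuspidal representations $\sigma$, and the representations $\Sigma\rtimes P_1$ with $P_1$ basic. They are finitely generated and projective, and every irreducible representation is a quotient of one of them. So every projective is a summand of a direct sum of basic ones. For a basic $P=\Sigma\rtimes P_1$, Lemma \ref{les}(a) becomes
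\begin{equation}\label{source}
0\to\Sigma\rtimes\Theta_{n-2j,r-j}P_1\to\Theta_{n,r}P\to\Theta_{n-2,r}P_1\to0,
\end{equation}
where the last term is present only if $\Sigma=\Sigma_0$.

\begin{lem}\label{support}
(a) The functor $\Theta_{n,r}$ preserves finite generation.

(b) If $\ell<0$, all $L_i\Theta_{n,r}$ vanish on $\M(\sigma,\fa,e)$. If $\ell\geq0$, they take values in the block $\M(\theta_{r(\sigma)},\fa,\ell)$ of $H_r$. In that case, $\Theta_{n,r}\pi\neq0$ for some irreducible $\pi$ in $\M(\sigma,\fa,e)$.
\end{lem}

\begin{proof}
Let $P$ be a basic projective in the block. We claim that $\Theta_{n,r}P$ is finitely generated, is nonzero exactly when $\ell\geq0$, and then lies in the stated block. For $P=\sigma$ this is Theorem \ref{known}(a) together with \eqref{jtheta}. In general it follows from \eqref{source} by induction on $n$.

Since $\Theta_{n,r}$ is right exact, (a) follows. Since $L_i\Theta_{n,r}M$ is a subquotient of the lift of a projective, the assertions about $L_i\Theta_{n,r}$ follow as well.

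Everything so far is symmetric in the two groups. So (a), applied to $\ind_{K'}^{H_r}\C$, shows that $\omega_{n,r}^{K'}$ is finitely generated over $G_n$. A nonzero component of it therefore has an irreducible quotient, which gives the last assertion.
\end{proof}

This proves Theorem \ref{block}(1). It also proves Theorem \ref{global}(1), because the $K$-fixed vectors of a finitely generated representation are finitely generated over the Hecke algebra of $K$.

\section{Some generalities on projective modules}

Here are the two passages from irreducible representations to arbitrary ones. The first is the application of \cite{NP} described in \cite[\S4]{Pr}, where the criterion is attributed to Chan and Savin. In this section $G=G_n$.

\begin{prop}\label{test}
Let $N$ be a finitely generated smooth representation of $G$. If $\Ext^1_G[N,\pi]=0$ for every irreducible $\pi$, then $N$ is projective.
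\end{prop}

\begin{proof}
We may work in one block, that is, with modules over an algebra $B$ finite over a finitely generated central algebra $A$. Let $M$ be a finitely generated $B$-module, and $\m$ a maximal ideal of $A$. Each $M/\m^kM$ has finite length, so $\Ext^1_B[N,M/\m^kM]=0$. By \cite[Proposition 5.2]{NP},
$$\Ext^1_B[N,M]\otimes_A\widehat A_\m\cong\varprojlim_k\Ext^1_B[N,M/\m^kM]=0 .$$
This holds for every $\m$, so $\Ext^1_B[N,M]=0$. Taking for $M$ the kernel of a surjection $B^d\to N$, we see that the surjection splits.
\end{proof}

\begin{cor}\label{flat}
Suppose $L_1\Theta_{n,r}\pi=0$ for every irreducible $\pi$ in a block $\M$. Then the component of $\omega_{n,r}$ attached to $\M$ is projective. Hence $L_i\Theta_{n,r}=0$ on $\M$ for all $i>0$.
\end{cor}

\begin{proof}
Decompose this component into isotypic parts $N$ under a compact open subgroup of $H_r$. Each $N$ is a $G$-summand of some $\omega_{n,r}^{K'}$, so it is finitely generated. The space $\Ext^1_G[N,\pi^\vee]$ is the dual of $\Tor_1^G[N,\pi]$ (see \cite[\S3]{NP}), which is zero. So Proposition \ref{test} applies to $N$.
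\end{proof}

\begin{prop}\label{yoneda}
Let $P$ be a finitely generated projective in a block $\M$, and $\eta$ an endomorphism of the functor $\Hom_G[P,-]$ on $\M$. If $\eta$ is injective on every irreducible representation, then $\eta$ is an isomorphism of functors.
\end{prop}

\begin{proof}
By Yoneda's lemma, $\eta$ is composition with some $u\in\End_G(P)$. The hypothesis says that the cokernel of $u$ has no irreducible quotient. Being finitely generated, the cokernel is zero. A surjective endomorphism of a noetherian module is bijective.
\end{proof}

\section{The lift of a cuspidal representation}

The lift of a cuspidal representation is usually not cuspidal. Nevertheless it has no self-extensions. As in the doubling method, we see this on the tensor product of $\omega$ with its complex conjugate.

\begin{lem}\label{orbits}
Let $H$ be the isometry group of an $\epsilon$-Hermitian space $V$. Then $H_i(H,\Sc(V^d))=0$ for all $i>0$ and $d\geq0$, where $H_i(H,-)=\Tor_i^H[\C,-]$.
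\end{lem}

\begin{proof}
First, $H_i(H',\C)=0$ for $i>0$ for every isometry group $H'$. Indeed, $H'$ acts properly on its Bruhat--Tits building (a line for $\OO(1,1)$), so this homology is that of the quotient space. The quotient is a closed chamber modulo a finite group of affine maps, which is contractible.

Next consider one orbit, that of $v=(v_1,\dots,v_d)$. Let $U$ be the span of the $v_i$. The stabilizer $H_v$ is the semidirect product of a unipotent group and the isometry group $H'$ of $U^\perp/(U\cap U^\perp)$. It has no nontrivial continuous positive character, so it is unimodular. Its unipotent radical is a union of compact subgroups. By Shapiro's lemma,
$$H_i(H,\Sc(H/H_v))=H_i(H_v,\C)=H_i(H',\C)=0\qquad(i>0).$$

Finally, filter $V^d$ by the dimension of the span. It suffices to treat a stratum $Y$ on which this dimension is constant. Send $v\in Y$ to its Gram matrix and its space of linear relations. This defines a continuous $H$-invariant map $f$ from $Y$ to a totally disconnected locally compact space $Z$. By Witt's theorem, the nonempty fibers of $f$ are single orbits. Now $H_i(H,\Sc(Y))$ is a non-degenerate $\Sc(Z)$-module. Taking a stalk is a filtered colimit, so the stalk of this module at $z$ is $H_i(H,\Sc(f^{-1}(z)))$. For $i>0$ all stalks vanish, so the module is zero.
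\end{proof}

\begin{prop}\label{rigid}
Let $\sigma$ be an irreducible cuspidal representation of $G_{n_0}$, and let $r\geq r(\sigma)$. Then $\Hom_{H_r}[\theta_r,\theta_r]=\C$, and $\Ext^i_{H_r}[\theta_r,\theta_r]=0$ for $i>0$.
\end{prop}

\begin{proof}
The first assertion holds because $\theta_r$ is irreducible. Put $\omega=\omega_{n_0,r}$. As $\sigma$ is cuspidal and $G_{n_0}$ has compact center, $\sigma^\vee\otimes\theta_r$ is a direct summand of $\omega$. In particular $\theta_r$ is unitarizable, and $\theta_r\otimes\theta_r^\vee$ is an $H_r$-summand of $\omega\otimes\overline\omega$.

The Weyl transform identifies $\omega\otimes\overline\omega$ with $\Sc(V_r\otimes_EW_{n_0})=\Sc(V_r^{n_0})$, with the natural action of the isometry group; see \cite[Chapitre 2]{MVW}. The space $\Ext^i_{H_r}[\theta_r,\theta_r]$ is the dual of $H_i(H_r,\theta_r\otimes\theta_r^\vee)$. It therefore vanishes for $i>0$ by Lemma \ref{orbits}.
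\end{proof}

\section{Vanishing of higher theta lifts}

\begin{prop}\label{exact}
If $\ell\geq2e-1$, then $L_i\Theta_{n,r}=0$ on $\M(\sigma,\fa,e)$ for all $i>0$, and the attached component of $\omega_{n,r}$ is projective.
\end{prop}

\begin{proof}
We argue by induction on $n$, for all $r$ at once. A cuspidal block is semisimple, so assume $n>n_0$. The inequality $\ell\geq2e-1$ is inherited by the types
$$(e,\ell),\qquad(e-1,\ell),\qquad(e-1,\ell-1),\qquad(e-1,\ell-2).$$
So the proposition is available for blocks of these types of smaller groups.

Let $M=\rho\rtimes M_1$ lie in the block, with $\rho$ irreducible cuspidal and $M_1$ irreducible. We claim that $L_i\Theta_{n,r}M=0$ for $i>0$. By Lemma \ref{les}(a) and induction, this holds unless $\rho=\nu^{-c}$ and $i=1$. In that case $e\geq1$, hence $\ell\geq1$, and
$$K=L_1\Theta_{n,r}M\quad\text{embeds in}\quad\Theta_{n-2,r}M_1 .$$
Suppose $K\neq0$. We compute its Jacquet module in two ways.

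{\bf Step 1:} \emph{Using $K=L_1\Theta_{n,r}M$.} By Lemma \ref{support}, $K$ lies in a block of $H_r$ with $\ell\geq1$ critical factors. So $(J_jK)^{\cusp}\neq0$ for some $j$. In Lemma \ref{les}(b), the term $L_1\Theta_{n-2j,r-j}(J_jM)^{\cusp}$ vanishes by induction. Hence $j=1$, and
$$0\neq K_1:=J_1K\;\subset\;\nu^{1-c}\otimes L_1\Theta_{n,r-1}M .$$

If $r\geq2$, apply Lemma \ref{les}(b) again, now to the pair $(n,r-1)$, and keep only the critical component for the new $\GL_1$. The first term is $L_1\Theta_{n-2,r-2}$ of a module of type $(e-1,\ell-2)$, so it vanishes. Thus $\GL_1$ acts by $\nu^{2-c}$ on the critical component of $J_1L_1\Theta_{n,r-1}M$. Since $\nu^{2-c}\neq\nu^{-c}$, Frobenius reciprocity gives
\begin{equation}\label{nohom}
\Hom_{H_{r-1}}[K_1,\nu^{-c}\rtimes N]=0\quad\text{for every smooth representation $N$ of $H_{r-2}$.}
\end{equation}

{\bf Step 2:} \emph{Using $K\subset\Theta_{n-2,r}M_1$.} By induction, $L_1\Theta_{n-2,r-1}M_1=0$. So Lemma \ref{les}(b) for the pair $(n-2,r)$ gives
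$$0\to\Theta_{n-4,r-1}J_1M_1\to J_1\Theta_{n-2,r}M_1\to\nu^{-c}\otimes\Theta_{n-2,r-1}M_1\to0 .$$
The group $\GL_1$ acts on $K_1$ by $\nu^{1-c}\neq\nu^{-c}$. Hence $K_1\subset\Theta_{n-4,r-1}M_2$, where $M_2$ is the critical component of $J_1M_1$, regarded as a representation of $G_{n-4}$.

If $e=1$, then $M_2=0$, which is a contradiction. If $e\geq2$, then $r\geq\ell\geq3$. The representation $\nu^{-c}\rtimes M_2$ has type $(e-1,\ell-1)$ with respect to $H_{r-1}$, so $L_1\Theta_{n-2,r-1}$ vanishes on it. Since $c(n-2,r-1)=c$, Lemma \ref{les}(a) gives an embedding
$$\Theta_{n-4,r-1}M_2\hookrightarrow\nu^{-c}\rtimes\Theta_{n-4,r-2}M_2 .$$
Its restriction to $K_1$ contradicts \eqref{nohom}. The claim is proved.

{\bf Step 3:} Every irreducible $\pi$ in the block embeds in some $M$ as above. For $i>0$ we obtain a surjection $L_{i+1}\Theta_{n,r}(M/\pi)\to L_i\Theta_{n,r}\pi$. The block has finite global dimension. So descending induction on $i$ shows that $L_i\Theta_{n,r}$ vanishes on all its representations of finite length, for every $i>0$. Corollary \ref{flat} extends this to the whole block, and gives projectivity.
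\end{proof}

\section{An orthogonality theorem}

Let $\Sigma$ be one of our generators for $\GL_j$. For a smooth representation $M$ of $G_n$ or of $H_r$, put
$$M_\Sigma=\Hom_{\GL_j}[\Sigma,\bar J_jM].$$
This is a smooth representation of $G_{n-2j}$ or of $H_{r-j}$. Its block is obtained by removing the factor $\Sigma$. The functor $M\mapsto M_\Sigma$ is exact and is right adjoint to the exact functor $N\mapsto\Sigma\rtimes N$. Therefore
\begin{equation}\label{adj}
\Ext^i[\Sigma\rtimes N,M]=\Ext^i[N,M_\Sigma].
\end{equation}

Since $\Sigma$ is finitely generated and projective, $\Hom_{\GL_j}[\Sigma,-]$ is a direct summand of a finite sum of functors of fixed vectors. It follows that $M\mapsto M_\Sigma$ preserves projectives, and that $\Hom_{\GL_j}[\Sigma,-]$ commutes with $\Theta_{n-2j,r-j}$. So for $j\leq r$, Lemma \ref{les}(b) gives a sequence, natural in $M$,
\begin{equation}\label{target}
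0\to\Theta_{n-2j,r-j}(M_\Sigma)\to(\Theta_{n,r}M)_\Sigma\to\Theta_{n,r-1}M\to0 .
\end{equation}
The last term is present only if $\Sigma=\Sigma_0$. The sequence is exact if $\Sigma\neq\Sigma_0$, or if $L_1\Theta_{n,r-1}M=0$.

\begin{prop}\label{orth}
Let $P\in\M(\sigma,\fa,e')$ be a projective representation of $G_{n'}$, and let $M\in\M(\sigma,\fa,e)$ be a representation of $G_n$. Assume that
$$e'<e\qquad\text{and}\qquad\ell\geq e+e' .$$
Assume also that $M$ is projective, or that $\ell\geq2e-1$. Then
$$\Ext^i_{H_r}[\Theta_{n',r}P,\Theta_{n,r}M]=0\qquad\text{for all }i\geq0 .$$
\end{prop}

\begin{proof}
If $\ell\geq2e-1$, then $\Theta_{n,r}$ is exact on the block of $M$, and $M$ has a finite projective resolution. So we may assume that $M$ is projective. We may also assume that $P$ is basic. We argue by induction on $n'$, for all admissible triples $(e',e,\ell)$.

{\bf Step 1:} \emph{The case $P=\sigma$.} Here $\fa$ is empty, $e'=0$, and $\ell\geq e\geq1$. Since $\theta_r$ is finitely generated, $\Ext^i[\theta_r,-]$ commutes with direct sums. So we may take $M=\Sigma_0\rtimes M_1$ with $M_1$ basic. By \eqref{source},
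\begin{equation}\label{base}
0\to\Sigma_0\rtimes\Theta_{n-2,r-1}M_1\to\Theta_{n,r}M\to\Theta_{n-2,r}M_1\to0 .
\end{equation}

A critical character of $\GL_1$ is the cokernel of an injective map $t-t_0:\Sigma_0\to\Sigma_0$. With \eqref{jtheta} and Frobenius reciprocity, this gives, for every smooth representation $N$ of $H_{r-1}$,
$$\Ext^i_{H_r}[\theta_r,\Sigma_0\rtimes N]=\Ext^{i-1}_{H_{r-1}}[\theta_{r-1},N].$$
If $e\geq2$, both outer terms of \eqref{base} therefore have vanishing $\Ext^*[\theta_r,-]$, by induction on $e$. The triples used are $(0,e-1,\ell-1)$ and $(0,e-1,\ell)$.

Let $e=1$, so that $M_1=\sigma$. As $\ell\geq1$, we have $\theta_{r-1}\neq0$. By Proposition \ref{rigid}, the long exact sequence of \eqref{base} reduces to
$$0\to\Hom[\theta_r,\Theta_{n,r}M]\to\C\to\C\to\Ext^1[\theta_r,\Theta_{n,r}M]\to0,$$
and the higher $\Ext$ groups vanish. It remains to show that the first term is zero.

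Every nonzero element of $\C[t,t^{-1}]=\End(\Sigma_0)$ acts injectively on $M$. By Proposition \ref{exact}, it also acts injectively on $\Theta_{n,r}M$. So $\Hom[\theta_r,\Theta_{n,r}M]$ is a torsion-free $\C[t,t^{-1}]$-module of finite dimension over $\C$. Hence it is zero.

{\bf Step 2:} \emph{The case $P=\Sigma\rtimes P_1$.} Use \eqref{source} for $P$. Its last term, when present, has no $\Ext$ groups into $\Theta_{n,r}M$, by induction for the triple $(e'-1,e,\ell)$. By \eqref{adj}, it remains to show that
$$\Ext^*_{H_{r-j}}[\Theta_{n'-2j,r-j}P_1,(\Theta_{n,r}M)_\Sigma]=0 .$$
Use \eqref{target}, in which $M$ and $M_\Sigma$ are projective. If $\Sigma\neq\Sigma_0$, there is one term, and induction applies with the triple $(e',e,\ell)$ and a smaller $\fa$. If $\Sigma=\Sigma_0$, there are two terms, with triples $(e'-1,e-1,\ell-1)$ and $(e'-1,e,\ell-1)$. Both triples satisfy the hypotheses.
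\end{proof}

\section{General smooth representations}

\begin{prop}\label{ff}
If $\ell\geq2e$, then $\Theta_{n,r}$ induces an isomorphism
$$\Ext^i_{G_n}[M',M]\xrightarrow{\ \sim\ }\Ext^i_{H_r}[\Theta_{n,r}M',\Theta_{n,r}M]$$
for all $i\geq0$ and all $M',M$ in $\M(\sigma,\fa,e)$.
\end{prop}

\begin{proof}
Write $\Theta=\Theta_{n,r}$, which is exact on the block by Proposition \ref{exact}. We argue by induction on $n$. For a cuspidal block, the statement follows from Proposition \ref{rigid}, since $\Ext^i[\theta_r,-]$ commutes with direct sums. So let $n>n_0$.

{\bf Step 1:} Let $P=\Sigma\rtimes P_1$ be a basic projective in the block, and write $\Theta'=\Theta_{n-2j,r-j}$. We have isomorphisms, natural in $M$,
\begin{align*}
\Ext^i_{H_r}[\Theta P,\Theta M]
&\cong\Ext^i_{H_r}[\Sigma\rtimes\Theta'P_1,\Theta M]\\
&\cong\Ext^i_{H_{r-j}}[\Theta'P_1,(\Theta M)_\Sigma]\\
&\cong\Ext^i_{H_{r-j}}[\Theta'P_1,\Theta'(M_\Sigma)]\\
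&\cong\Ext^i_{G_{n-2j}}[P_1,M_\Sigma]\\
&\cong\Ext^i_{G_n}[P,M].
\end{align*}
The second and fifth are \eqref{adj}. The fourth is the inductive hypothesis, for type $(e,\ell)$ or $(e-1,\ell-1)$. If $\Sigma\neq\Sigma_0$, the first and third are immediate from \eqref{source} and \eqref{target}.

Let $\Sigma=\Sigma_0$. The first isomorphism then follows from \eqref{source} and Proposition \ref{orth} for the triple $(e-1,e,\ell)$. For the third, note that $\ell-1\geq2e-1$. So \eqref{target} is exact by Proposition \ref{exact}. Its last term contributes nothing, by Proposition \ref{orth} for the triple $(e-1,e,\ell-1)$.

In particular, $\Ext^i_{H_r}[\Theta P,\Theta M]=0$ for $i>0$.

{\bf Step 2:} The isomorphism just found in degree zero need not be inverse to the map induced by $\Theta$. To compare them, consider the composite
$$\eta:\Hom_{G_n}[P,M]\xrightarrow{\ \Theta\ }\Hom_{H_r}[\Theta P,\Theta M]\cong\Hom_{G_n}[P,M].$$
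Let $\pi$ be irreducible, and let $f:P\to\pi$ be nonzero. By Step 1, $\Hom[\Theta P,\Theta\pi]\neq0$, so $\Theta\pi\neq0$. Since $f$ is surjective, so is $\Theta f$, and hence $\Theta f\neq0$. Thus $\eta$ is injective on every irreducible representation. By Proposition \ref{yoneda}, it is bijective for every $M$.

This proves the proposition when $M'$ is a basic projective, and therefore when $M'$ is any projective.

{\bf Step 3:} Let $P_\bullet\to M'$ be a projective resolution. Then $\Theta P_\bullet\to\Theta M'$ is a resolution, and its terms are acyclic for $\Hom_{H_r}[-,\Theta M]$. So $\Ext^*_{H_r}[\Theta M',\Theta M]$ is the cohomology of $\Hom_{H_r}[\Theta P_\bullet,\Theta M]$. By Step 2, $\Theta$ identifies $\Hom_{G_n}[P_\bullet,M]$ with this complex.
\end{proof}

\section{Back to the two theorems}

It remains to show that the bounds are sharp, and to put the blocks together.

\begin{lem}\label{late}
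The block $\M(\sigma,\fa,e)$ contains an irreducible representation $\pi$ such that $\Theta_{n,r}\pi=0$ whenever $\ell<2e$.
\end{lem}

\begin{proof}
The companion tower has the same critical class. Lemma \ref{support}(b), applied to that tower, gives an irreducible $\pi$ in the block with $r^-(\pi)=r^-(\sigma)+|\fa|$. Using Theorem \ref{known}(b) for both $\pi$ and $\sigma$, we get
$$r(\pi)=n-(n_0-r(\sigma))-|\fa|=r(\sigma)+|\fa|+2e.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{block}]
Part (1) was proved in Section 3. Part (3) follows from Proposition \ref{ff} and Lemma \ref{late}. In part (2), exactness and projectivity are equivalent by Corollary \ref{flat}, and they hold for $\ell\geq2e-1$ by Proposition \ref{exact}.

Suppose that $0\leq\ell\leq2e-2$. We construct $M$ in the block with $L_1\Theta_{n,r}M\neq0$, by induction on $e$.

Assume first that $\ell=0$ or $\ell=2e-2$. Then there is an irreducible $\pi'\in\M(\sigma,\fa,e-1)$ with
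$$\Theta_{n-2,r}\pi'\neq0,\qquad\Theta_{n-2,r-1}\pi'=0 .$$
For $\ell=0$ this follows from Lemma \ref{support}(b). For $\ell=2e-2$ it follows from Lemma \ref{late} and part (3). Take $M=\nu^{-c}\rtimes\pi'$. By Lemma \ref{les}(a), $L_1\Theta_{n,r}M$ surjects onto $T_1$, which contains $\Theta_{n-2,r}\pi'\neq0$.

Assume now that $0<\ell<2e-2$. Then $0\leq\ell-1\leq2(e-1)-2$. By induction, there is $M_1\in\M(\sigma,\fa,e-1)$ with $L_1\Theta_{n-2,r-1}M_1\neq0$. For any critical character $\rho\neq\nu^{-c}$, Lemma \ref{les}(a) gives
$$L_1\Theta_{n,r}(\rho\rtimes M_1)=\rho\rtimes L_1\Theta_{n-2,r-1}M_1\neq0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Part (1) was proved in Section 3. By Theorem \ref{known}(b), we always have $r(\sigma)\leq n_0$. So every block of $G_n$ satisfies
\begin{equation}\label{ineq}
\ell-2e\geq r-n .
\end{equation}
Let $W_{n_a}$ be the anisotropic kernel of $W_n$, and $k$ the Witt index of $W_n$. The compact group $G_{n_a}$ has an irreducible representation $\sigma_a$ with $r^-(\sigma_a)=0$, and then $r(\sigma_a)=n_a$. The block $\M(\sigma_a,\emptyset,k)$ has type $(k,r-n_a)$, so equality holds for it in \eqref{ineq}.

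For (2), projectivity is clear if $G_n$ is compact. If $r\geq n-1$, it follows from \eqref{ineq} and Proposition \ref{exact}. Conversely, let $k\geq1$. For $r=n-2$, the block above has type $(k,2k-2)$, so $\Theta_{n,n-2}$ is not exact. The mixed model gives $\omega_{n,r+1}\cong\omega_{n,r}\otimes\Sc(W_n)$ as representations of $G_n$. Therefore, as functors to vector spaces,
$$\Theta_{n,r+1}M\cong\Theta_{n,r}(\Sc(W_n)\otimes M).$$
So exactness for $r$ implies exactness for $r+1$, and exactness fails for all $r\leq n-2$.

For (3), the same block shows that $\Theta_{n,r}$ is not faithful if $r<n$. If $r\geq n$, then Theorem \ref{block}(3) applies to every block, by \eqref{ineq}. By Lemma \ref{support}(b) and Theorem \ref{known}(a), the block of $H_r$ containing a lift determines $\sigma$ and $\fa$. For given $n$, it therefore also determines $e$. So distinct blocks of $G_n$ are sent to distinct blocks of $H_r$, and (3) follows.

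For (4), we may again assume that $M'\in\M(\sigma,\fa,e')$ and $M\in\M(\sigma,\fa,e)$ with the same $\sigma$ and $\fa$. Then $e'<e$ and $\ell\geq2e$. Since $\Theta_{n',r}$ is exact, we may replace $M'$ by the terms of a finite projective resolution. Now apply Proposition \ref{orth}.
\end{proof}

\section{Some applications}

The first application identifies the commutant of $H_r$ in the Weil representation. For a metaplectic group, $\Hecke(K\backslash G_n/K)$ denotes the genuine part of the Hecke algebra.

\begin{cor}
Let $r\geq n$, and let $K$ be a compact open subgroup of $G_n$. Then the action map $\Hecke(K\backslash G_n/K)\to\End_{H_r}(\omega_{n,r}^K)$ is an isomorphism. Moreover, $\Ext^i_{H_r}[\omega_{n,r}^K,\omega_{n,r}^K]=0$ for $i>0$.
\end{cor}

\begin{proof}
Apply Theorem \ref{global}(3) to the projective representation $\ind_K^{G_n}\C$, or to its genuine part. Its lift is $\omega_{n,r}^K$.
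\end{proof}

Next, let $\theta(\pi)$ denote the irreducible quotient of $\Theta_{n,r}\pi$. Chen and Zou \cite{CZ} proved that $\Theta_{n,r}\pi$ is irreducible for unitary $\pi$ in the stable range; we use this only for $r>n$. Combined with Theorem \ref{global}(3), it shows that the classical correspondence preserves extensions.

\begin{cor}
Let $r>n$, and let $\pi,\pi'$ be irreducible unitary representations of $G_n$. Then $\Ext^i_{H_r}[\theta(\pi),\theta(\pi')]\cong\Ext^i_{G_n}[\pi,\pi']$ for all $i$.
\end{cor}

Away from the stable range, the Weil representation can give an equivalence of blocks.

\begin{cor}
If $r=r(\sigma)+|\fa|$, then $\Theta_{n,r}$ is an equivalence from the block $\M(\sigma,\fa,0)$ of $G_n$ to the block $\M(\theta_{r(\sigma)},\fa,0)$ of $H_r$.
\end{cor}

\begin{proof}
The type is $(0,0)$, so $\Theta_{n,r}$ is exact and fully faithful on the block. By \eqref{source} and induction, it carries the basic projectives of the first block onto those of the second. Every object of the second block is the cokernel of a map between direct sums of basic projectives. It therefore lies in the essential image.
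\end{proof}

Finally, suppose that $G_n$ is a connected linear group and that $r\geq n$. Let $\pi$ be irreducible, with Aubert--Zelevinsky dual $D(\pi)$. Let $d$ be the split rank of the center of the Levi subgroup carrying its cuspidal support. An exact functor respects Yoneda products. So Theorem \ref{global}(3) carries the duality theorem of \cite{NP} over to $H_r$: for every smooth representation $M$ of $G_n$, the pairing
$$\Ext^i_{H_r}[\Theta\pi,\Theta M]\times\Ext^{d-i}_{H_r}[\Theta M,\Theta D(\pi)]\to\Ext^d_{H_r}[\Theta\pi,\Theta D(\pi)]\cong\C$$
is nondegenerate. The degree $d$ is that of $G_n$, however large $H_r$ may be.

\end{document}
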